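# Real zeros of derivatives of real meromorphic functions: proof of the Hellerstein–Shen–Williamson conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Hellerstein, Shen and Williamson on real meromorphic functions $f$ with simple real poles for which $f,f',f''$ have only real zeros. We also prove, with no assumption on the poles, that a real transcendental meromorphic function $f$ is entire if $f$ and $f^{(k)}$ have only real zeros for a single $k\ge3$. In contrast, when multiple poles are allowed, $f,f',f''$ can have only real zeros and poles while $f$ grows arbitrarily fast.

## 1. Introduction

A meromorphic function in $\mathbb C$ is *real* if it maps $\mathbb R$ into $\mathbb R\cup\{\infty\}$. Wiman conjectured that a real entire function $f$ such that $f$ and $f''$ have only real zeros lies in the Laguerre–Pólya class. This was proved by Levin and Ostrovskii [14], Sheil-Small [15], and Bergweiler, Eremenko and Langley [1]. Edwards and Hellerstein [3] and Langley [7] proved the same with $f''$ replaced by $f^{(k)}$, for any $k\ge3$.

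For functions with poles, the following was conjectured in 1984 [4]. We use the formulation in [11, 12].

**Conjecture (Hellerstein, Shen, Williamson).** Let $f$ be a real transcendental meromorphic function with at least one pole. If all zeros and poles of $f,f',f''$ are real and all poles of $f$ are simple, then
$$f(z)=A\tan(az+b)+A_1z+A_0 \tag{1.1}$$
with real constants.

As surveyed in [12], this was known under any one of the following additional hypotheses:

- $f'$ omits a finite value ([4, 6] and later refinements);
- $f$ has infinitely many poles and $f''/f'$ has finitely many zeros [10];
- $f$ has infinitely many zeros and poles, all simple and interlaced [11];
- $f''/f$ has no zeros [12].

We prove the conjecture in a stronger form, which makes no assumption on $f'$.

**Theorem 1.** *Let $f$ be a real transcendental meromorphic function with at least one pole, all its poles being real and simple. Suppose that $f$ has finitely many non-real zeros and that $f''$ has only real zeros. Then $f$ is given by (1.1) or by*
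$$f(z)=A(az+b)\cot(az+b)+A_1z+A_0, \tag{1.2}$$
*with real constants and $aA\neq0$. In case (1.2), $f'$ has infinitely many non-real zeros. In particular, the conjecture is true.*

Hinkkanen [5] proved that a non-entire meromorphic function is rational if it and *all* its derivatives have only real zeros. For a single derivative of order $k\ge3$, real functions with infinitely many poles had been treated only in special classes [8, 9, 10, 11]. The next theorem has no hypothesis on growth, or on the location or multiplicity of the poles.

**Theorem 2.** *Let $f$ be a real transcendental meromorphic function and let $k\ge3$.*

*(a) If $f$ has infinitely many poles, then $f$ or $f^{(k)}$ has infinitely many non-real zeros.*

*(b) If $f$ and $f^{(k)}$ have only real zeros, then $f$ is entire. Hence, by [3, 7], it lies in the Laguerre–Pólya class.*

Both parts fail for $k=2$, as $\tan z$ shows. In that case we have a structure theorem. Write $z=x+iy$ and $\ell^*(z)=\overline{\ell(\bar z)}$.

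**Theorem 3.** *Let $f$ be a real meromorphic function with infinitely many poles, such that $f$ and $f''$ have finitely many non-real zeros.*

*(a) There are $c,C>0$ and a polynomial $\ell\ne\ell^*$ of degree at most $1$ such that $f(z)=\ell(z)\,(1+O(y^Ce^{-cy}))$ as $y\to+\infty$, uniformly in $x$.*

*(b) If all but finitely many poles are real and simple, then*
$$\frac{f(z)-\ell(z)}{f(z)-\ell^*(z)}=\Theta(z)e^{icz},$$
*where $\Theta$ is rational and $|\Theta|=1$ on $\mathbb R$.*

With multiple poles there is no bound on growth.

**Theorem 4.** *Given integers $m_j\ge3$ for $j\ge 1$, there is a real meromorphic function $f$ with a pole of order $m_j$ at each $\pi j$, such that $f,f',f''$ have only real zeros and poles. In particular, $T(r,f)$ can grow arbitrarily fast.*

Apart from classical function theory, the proofs use two results.

**Theorem A** (Bergweiler and Langley [2]). *Let $k\ge2$. As $g$ ranges over the meromorphic functions on a domain for which $g$ and $g^{(k)}$ have no zeros, the functions $g'/g$ form a normal family.*

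**Theorem B** (Langley [11, Theorem 1.2]). *Let $f=f_1/f_2$ have infinite order and finitely many non-real zeros and poles, where $f_1,f_2$ are real entire functions without common zeros and one of them has finite lower order. Then $f''$ has infinitely many non-real zeros.*

Theorem 4 shows that the hypothesis on lower order in Theorem B cannot be dropped.

**Method.** The main tool is the quotient
$$w=\frac{h'(z)-\operatorname{Im}h(z)/y}{iy\,h''(z)},\qquad h=f^{(k-2)}.$$
Its numerator vanishes when the tangent to the graph of $h$ at $z$ is a real line. Its use is suggested by Klein's formula, which relates the real inflection points of a real algebraic curve to its isolated bitangents.

We show that $\log^+|w|$ is subharmonic with zero boundary values. If it tends to $0$ at infinity, a gradient flow argument shows that $f$ has finitely many poles. Otherwise it grows linearly, and then $f$ is exponentially close to a polynomial in a half-plane. For simple poles, a residue identity with non-negative terms then determines $f$.

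**Notation.** $H$ is the open upper half-plane, with hyperbolic metric $|dz|/y$. The letter $C$ denotes positive constants, not always the same. *In angles* means as $z\to\infty$, uniformly in each sector $\varepsilon\le\arg z\le\pi-\varepsilon$.

## 2. Two general lemmas

**Lemma 2.1.** *Let $S\ge0$ be continuous and subharmonic on $\{z\in H:|z|>r_0\}$, and let it tend to $0$ at each real point with $|x|>r_0$. Suppose that $S\le A(|z|^2/y)^A$ for some $A>0$ and all large $|z|$, and that $S\le cy+o(|z|)$ in angles, where $c\geq0$. Then*
$$S(z)\le cy+o(1)\quad\text{as }z\to\infty\text{ in }H.$$
*If moreover $S$ is subharmonic on all of $H$ and tends to $0$ at every real point, then $S\le cy$ on $H$.*

*Proof.* Extend $S$ by $0$ to the lower half-plane. It is then subharmonic for $|z|>r_0$. By the Hardy–Littlewood inequality, for every $p>0$ the value $S(z)^p$ is at most $C_p$ times the mean of $S^p$ over the disc with centre $z$ and radius $|z|/2$. Taking $pA<1$ gives $S=O(|z|^A)$.

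For small $\varepsilon$, the Phragmén–Lindelöf principle now gives $S\le(c+1)|x|\tan\varepsilon+C_\varepsilon$ for large $z$ in the two sectors of opening $\varepsilon$ adjacent to $\mathbb R$. Hence $S\le cy+o(|z|)$ uniformly in $H$.

Apply the same principle to $S-cy$ on $H\cap\{|z|>r_0+1\}$. It bounds $S-cy$ by a multiple of the harmonic measure of the semicircle, which tends to $0$ at infinity. The last assertion follows from the maximum principle. ∎

Given a continuous $N:H\to[0,\infty]$, call a closed disc $V\subset\mathbb C$ a *peak* if $N$ is bounded on $H\cap\partial V$ but unbounded on $H\cap V$.

**Lemma 2.2.** *Let $K\subset H$ be compact. Suppose that $Z=N^{-1}(\{0,\infty\})$ has no accumulation point in $H\setminus K$, and that on $H\setminus(K\cup Z)$ the function $N$ is smooth and*
$$y|\nabla\log N|\ge1/4.$$
*Then there is no sequence of pairwise disjoint peaks tending to infinity. If $K=\emptyset$ and $V$ is a peak, then $N$ is bounded on $H\setminus V$.*

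*Proof.* For the first assertion, enlarge $K$ to a closed disc in $H$ which contains the original set in its interior and satisfies $\partial K\cap Z=\emptyset$. The set $X=H\setminus(\operatorname{int}K\cup Z)$ is connected.

Put $\phi=\log N$ and consider the flow of $\nabla\phi/|\nabla\phi|^2$. Along it $\phi$ increases at unit rate, and the hyperbolic speed is at most $4$. Since the hyperbolic metric is complete, a trajectory continues forever in either time direction unless it meets $K$.

Let $t_0=\max_{\partial K}\phi$ and $W_t=\{z\in H\setminus K:\phi(z)>t\}$. We claim that for $t>t_0$ every component $\Gamma$ of $W_t$ is met by a trajectory starting on $\partial K$.

Suppose not. Then the union $\mathcal B$ of the full trajectories through $\Gamma\setminus Z$ is a non-empty open subset of $X\setminus K$. It is also closed in $X$. Indeed, let $z_n\in \mathcal B$ tend to $z\in X$, and choose $T\geq0$ with $\phi(z)+T>t$. Up to time $T$, the trajectories from $z_n$ stay in a compact subset of $X$, so they converge to the trajectory from $z$. Their endpoints lie in $\Gamma$ for large $n$, and the limiting endpoint lies in $\overline\Gamma\cap W_t=\Gamma$. So $z\in\mathcal B$. Thus $\mathcal B=X$, which is impossible because $\partial K\subset X$. This proves the claim.

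These trajectories from $\partial K$ reach the level $\phi=t_0+1$ within a bounded hyperbolic distance of $K$. They therefore meet a fixed compact subset of $W_{t_0}\setminus Z$. Cover that set by $n$ discs in $W_{t_0}\setminus Z$. For $t>t_0+1$, the images of these discs under the flow for time $t-t_0$ are connected subsets of $W_t$, and together they meet every component. So $W_t$ has at most $n$ components. But $n+1$ disjoint peaks outside $K$ would give $n+1$ components for large $t$.

If $K=\emptyset$, the same argument gives $\mathcal B=X$, so every $W_t$ is connected. For large $t$ it meets $V$ but not $\partial V$, and so it lies in $V$. ∎

## 3. Taylor remainders at the conjugate point

Fix $k\ge2$ and a real transcendental meromorphic function $f$. Put $d=\bar z-z=-2iy$. For $g$ meromorphic on a subdomain of $H$ and $0\le j\le k$, define
$$R_j[g]=\overline{g^{(k-j)}(z)}-\sum_{m=0}^{j-1}g^{(k-j+m)}(z)\frac{d^m}{m!}.$$
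This is real-linear in $g$. Set
$$w_j=\frac{j!\,R_j[f]}{d^jf^{(k)}},\qquad w=w_2,\qquad R=R_2[f],\qquad N=y^{-1/2}|R|,$$
$$s=\log^+|w|,\qquad S=\max_{1\le j\le k}\log^+\frac{|w_j|}{2k}.$$
Note that $|w_0|=1$.

**Lemma 3.1.**

*(i) The functions $s$ and $S$ tend to $0$ at every real point. They are continuous and subharmonic on $H$ away from the zeros of $f^{(k)}$.*

*(ii) Away from the zeros and poles of $f^{(k)}$, the zeros of $N$ are isolated, and off these zeros $y|\nabla\log N|\ge |w|^{-1}-\frac12$.*

*(iii) Every sufficiently small disc centred at a pole of $f$ in $H\cup\mathbb R$ is a peak of $N$.*

*Proof.* Let $x_0\in\mathbb R$ and $1\le j\le k$, and write $f^{(k-j)}=\sum b_nt^n$ with $t=z-x_0$. Since $f$ is real, $R_j[f]/d^j$ is the divided difference of $f^{(k-j)}$ at the nodes $z$ (taken $j$ times) and $\bar z$. The corresponding divided difference of $t^n$, for $n\in\mathbb Z$, is a sum of $|\binom nj|$ monomials of modulus $|t|^{n-j}$. Hence, as $z\to x_0$,
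$$\left|\frac{R_j[f]}{d^j}\right|\le\sum_n\left|b_n\binom nj\right||t|^{n-j}=(1+o(1))\frac{|f^{(k)}(z)|}{j!}.$$
So $\limsup|w_j|\le1$ at $x_0$. At a pole of $f$ in $H$, comparison of orders gives $w_j\to0$.

Differentiation gives, for $j\ge1$,
$$\partial R_j[g]=-g^{(k)}\frac{d^{j-1}}{(j-1)!},\qquad\bar\partial R_j[g]=R_{j-1}[g].$$
Since $y^2\Delta=-d^2\partial\bar\partial$, it follows that
$$y^2\Delta\log|w_j|=j+\operatorname{Re}\left(\frac{j(j-1)}{w_j}-\frac{j^2w_{j-1}}{w_j^2}\right).$$
At a point where $S>0$, choose $j$ attaining the maximum. Then $|w_j|>2k$ and $|w_{j-1}|\le|w_j|$, so the right side is positive near that point. Thus $S$ is subharmonic.

For $j=2$ we also have $dR_1[g]=R_2[g]+\overline{R_2[g]}$. Therefore
$$\partial R=-df^{(k)},\qquad d\,\bar\partial R=R+\bar R,\qquad\partial\bar\partial R=-f^{(k)}. \tag{3.1}$$
These three identities yield
$$y^2\Delta\log|w|=2-2\operatorname{Re}\frac{\bar R}{Rw},\qquad y|\nabla\log N|=\left|\frac1w+\frac{R}{2\bar R}\right|. \tag{3.2}$$
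The first formula shows that $s$ is subharmonic, and the second gives the inequality in (ii). At a zero of $R$ with $f^{(k)}\neq0$ we have $|\partial R|>|\bar\partial R|$, so the zero is isolated.

For (iii), $N$ tends to infinity at a pole in $H$. At a real pole $x_0$ with $f^{(k-2)}\sim b(z-x_0)^{-m}$,
$$R(x_0+iy)\sim b\,(iy)^{-m}\big((-1)^m-1-2m\big),$$
so $N$ is unbounded there. Near any other real point $R=O(y^2)$, so $N$ is bounded. ∎

**Proposition 3.2.** *Suppose that $f^{(k)}$ has finitely many non-real zeros and that $s\to0$ as $z\to\infty$ in $H$. Then $f$ has finitely many poles. If in addition $f^{(k)}$ has only real zeros, then $f$ is entire.*

*Proof.* By Lemma 3.1(i), $|w|\le4/3$ outside a compact subset of $H$. Lemmas 3.1 and 2.2 give the first assertion.

If $f^{(k)}$ has only real zeros, then $s\equiv0$ by the maximum principle, and Lemma 2.2 applies with $K=\emptyset$. Suppose $f$ has a pole, which we may take in $H\cup\mathbb R$. Then $N$ is bounded outside a small disc about it.

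The function $u=y^{-1}\operatorname{Im}f^{(k-2)}$ satisfies $\partial u=R/d^2$, so $|\nabla u|\le Cy^{-3/2}$ outside that disc. Hence $|u|\le C(|z|+y^{-1/2})$ for large $|z|$. By symmetry $\operatorname{Im}f^{(k-2)}=O(|z|^2)$ as $z\to\infty$ in the plane. So $f$ is rational, a contradiction. ∎

## 4. Asymptotic behaviour

In Sections 4–6, $f$ is real and transcendental, and **$f$ and $f^{(k)}$ have finitely many non-real zeros**. Put
$$L=\frac{f'}f,\qquad M=\frac{f^{(k+1)}}{f^{(k)}},\qquad U=C_0+\log\frac{(1+y^2|L|^2)^{k/2}\,|f|}{y^k|f^{(k)}|},$$
where $C_0$ is a sufficiently large constant.

**Lemma 4.1.** *Outside a compact subset of $H$, the function $U$ is smooth and*
$$U\ge1,\qquad y^2|\Delta U|\le C,\qquad y|\nabla U|\le CU,\qquad S\le U+C. \tag{4.1}$$

*Proof.* For $z$ outside a compact subset of $H$, the disc with centre $z$ and radius $y/2$ contains no zeros of $f$ or $f^{(k)}$. By Theorem A, the functions $L_z(\zeta)=yL(z+y\zeta)$ form a normal family on $|\zeta|<1/2$. By equicontinuity there is $\rho>0$ such that, on $|\zeta|<\rho$,
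$$|L_z|\le2\ \text{ if }|L_z(0)|\le1,\qquad |1/L_z|\le2\ \text{ if }|L_z(0)|>1. \tag{4.2}$$

The quotient $f^{(j)}/f$ is a differential polynomial in $L$. With $G=1/L$, the functions $Q_j=G^jf^{(j)}/f$ satisfy
$$Q_1=1,\qquad Q_{j+1}=GQ_j'+(1-jG')Q_j.$$
So $Q_j=Q_j[G]$ is a differential polynomial in $G$ with constant term $1$. Moreover $Q_k\ne0,\infty$ at poles of $f$, and
$$U=C_0+\tfrac k2\log(1+|G|^2/y^2)-\log|Q_k|. \tag{4.3}$$

Apply Cauchy's estimates in (4.2), using the definition of $U$ in the first case and (4.3) in the second. This gives smoothness, the first two inequalities in (4.1), and
$$y^j|f^{(j)}/f|\le C(1+y|L|)^j\qquad(j\le k).$$
The last bound implies $|w_j|\le Ce^U$, so $S\le U+C$.

Finally, $U(z+y\zeta)$ is at least $1$ and has bounded Laplacian on a fixed disc. Subtracting the logarithmic potential of its Laplacian and applying Harnack's inequality gives the gradient bound. ∎

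**Lemma 4.2.** *There is $c\ge0$ such that*
$$U\ge cy-C\log y\quad\text{for all large }y,\qquad U=cy+o(|z|)\quad\text{in angles}. \tag{4.4}$$
*As $z\to\infty$ in $H$,*
$$U\le C|z|(|z|/y)^C,\qquad s\le cy+o(1),\qquad|w_j|\le Ce^{cy}\quad(j\le k). \tag{4.5}$$

*Proof.* For suitable $C$ and $Y$, the function $v=U+C\log y$ is positive and superharmonic on $y>Y$. Let $c=\inf v/(y-Y)$. This gives the first part of (4.4).

By the classical Phragmén–Lindelöf theorem of Ahlfors and Heins for a half-plane, the non-negative function $v-c(y-Y)$ has integral $o(r)$ against $\sin\theta\,d\theta$ over the semicircle $z=iY+re^{i\theta}$. By the gradient bound, the functions $U(r\zeta)/r$ are therefore locally bounded and equicontinuous on $H$ as $r\to\infty$. Their only possible limit is $c\operatorname{Im}\zeta$. This proves (4.4).

Integrating $y|\nabla\log U|\le C$ along the circular arc from $i|z|$ to $z$ gives the first bound in (4.5). The others follow from Lemma 2.1 applied to $s$ and $S$, since $s\le S+\log 2k$. ∎

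**Lemma 4.3.** *Suppose $c>0$. There is a polynomial $P\not\equiv0$ of degree less than $k$ such that, with $E=f-P$, the following hold for all large $y$, uniformly in $x$:*
$$y|L|\le C,\qquad |E^{(j)}|\le C|P|\,y^Ce^{-cy}\quad(0\le j\le k), \tag{4.6}$$
$$E^{(j)}(z)=\frac{(-i)^{k-j}}{(k-j-1)!}\int_0^\infty t^{k-j-1}f^{(k)}(z+it)\,dt\quad(0\le j<k), \tag{4.7}$$
$$\log|f^{(k)}|=-U+\log|P|-k\log y+O(1). \tag{4.8}$$
*In angles, $\log|f^{(k)}|=-cy+o(|z|)$ and $M\to ic$.*

*Proof.* Suppose that $y_n\to\infty$ and $y_n|L(z_n)|\to\infty$. By (4.2), a subsequence of $G_n=1/L_{z_n}$ converges on $|\zeta|<\rho$ to a holomorphic function $G_\infty$ with $G_\infty(0)=0$. By (4.3) and (4.4), $Q_k[G_\infty]\equiv0$. Hence $G_\infty\not\equiv0$, and $1/G_\infty=q'/q$ for a polynomial $q$ of degree less than $k$. So $1/G_\infty$ has a positive residue at $0$. All residues of $1/G_n$ are negative, and integration over a small circle gives a contradiction.

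Thus, for large $y$, we have $y|L|\le C$. It follows that
$$|f(z+it)|\le|f(z)|(1+t/y)^C\quad(t\geq0),\qquad |f^{(k)}/f|\le Cy^Ce^{-cy}.$$
Define $E$ by (4.7) with $j=0$. Then (4.7) holds for all $j<k$, $E^{(k)}=f^{(k)}$, and $|E^{(j)}|\le C|f|y^Ce^{-cy}$. So $P=f-E$ is a polynomial of degree less than $k$, and $P/f\to1$ as $y\to\infty$.

This gives (4.6) and (4.8). The asymptotic formula for $\log|f^{(k)}|$ follows from (4.4). Differentiating this harmonic function gives $M\to ic$. ∎

Write $P=P_1+iP_2$ with $P_1,P_2$ real polynomials. Taylor's formula gives
$$R_j[P]=-2i\,P_2^{(k-j)}(\bar z)\qquad(1\le j\le k). \tag{4.9}$$

The next lemma allows us to integrate $M$ along contours that cross the real axis.

**Lemma 4.4.** *Suppose that $c>0$ and $f$ has finitely many non-real poles. Fix $a\in\{-2,2\}$ and put $M_r(\zeta)=M(r(a+\zeta))$. There are $q\in\mathbb N$ and a rhombus $\Lambda$ with vertices $\pm1,\pm i\eta$ such that*
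$$\chi(\zeta)=\exp\big(-(1-\zeta^2)^{-q}\big)$$
*extends continuously to $\overline\Lambda$ and, uniformly for large $r$,*
$$|\chi(\zeta)M_r(\zeta)|\le C|\operatorname{Im}\zeta|^2\qquad(\zeta\in\partial\Lambda\setminus\{\pm1\}). \tag{4.10}$$

*Proof.* Let $v=1+\log(1+y^2|L|^2)$. For large $|z|$ we have $y|\nabla v|\le Cv$. In the first case of (4.2) this follows from Cauchy's estimate. In the second it follows from Harnack's inequality for $\log|2L_z|$, because $L_z$ has no poles.

By (4.6), $v(iy)$ is bounded for large $y$. Integration along circles gives $v\le C(|z|/y)^C$. Differentiating the definition of $U$ and using (4.1) and (4.5), we obtain, for some $p$ and all large $z\in H$,
$$|M|\le|L|+C(U+v)/y\le\exp\big(C(|z|/y)^p\big).$$
By symmetry, $|M_r(\zeta)|\le\exp(C|\operatorname{Im}\zeta|^{-p})$ for $|\zeta|\le1$.

Take $q>p$, and take $\eta$ so small that $|\arg(1-\zeta^2)|\le\pi/(3q)$ on $\Lambda$. Then $|\chi|\le\exp(-\frac12|1-\zeta^2|^{-q})$. On $\partial\Lambda$ the quantities $|1-\zeta^2|$ and $|\operatorname{Im}\zeta|$ are comparable, and (4.10) follows. ∎

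When integrating over $\partial\Lambda$, we omit the discrete set of $r$ for which $M_r$ has a pole at $1$ or $-1$.

**Proposition 4.5.**

*(i) If $f$ has infinitely many poles, then $c>0$ and $P_2^{(k-2)}\not\equiv0$.*

*(ii) If $f$ has finitely many poles and $f^{(k)}$ has only real zeros, then $f$ is entire.*

*Proof.* (i) If $c=0$, then $s\to0$ by (4.5), contrary to Proposition 3.2. Suppose that $c>0$ and $P_2^{(k-2)}\equiv0$. Then $R_2[f]=R_2[E]$, and Lemma 4.3 gives $s=o(|z|)$ in angles. Lemma 2.1 again gives $s\to0$, with the same contradiction.

(ii) Suppose $c>0$. For large $r$, all poles of $M_r$ in $\Lambda$ are real and have positive residues. By (4.10), dominated convergence and Lemma 4.3,
$$0\le\frac1{2\pi i}\int_{\partial\Lambda}\chi M_r\,d\zeta\ \longrightarrow\ -\frac c\pi\int_{-1}^1\chi(t)\,dt<0.$$
Hence $c=0$, and Proposition 3.2 applies. ∎

For $k=2$, Proposition 4.5(i) and (4.6) prove **Theorem 3(a)**, with $\ell=P$.

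## 5. Proof of Theorem 2

Part (b) follows from part (a) and Proposition 4.5(ii). To prove (a), keep the assumptions of Section 4, and suppose that $k\ge3$ and that $f$ has infinitely many poles. Then $c>0$, and $n=\deg P_2$ satisfies $n\ge k-2\ge1$ and $\deg P\le n+1$.

We shall find a region in which $R_2[P]$ is negligible compared with $f^{(k)}$. In that region we pass from $R_2[f]$ to $R_2[E]$, and we then apply Lemma 2.2.

Put $r=|z+2i|$ and $\tau=cy/\log r$, so that $e^{cy}=r^\tau$. For large $r$ and $\tau\ge1/2$, (4.6) gives
$$|E^{(j)}|\le Cy^Cr^{n+1-\tau}\qquad(0\le j\le k). \tag{5.1}$$

**Step 1.** *There is $\delta\in(0,1/10)$ such that, for large $r$ and $\tau\ge1-2\delta$,*
$$|f^{(k)}|\ge C^{-1}y^{-k}r^{n-\tau}. \tag{5.2}$$

Suppose that $|R_k[E]|\le|P_2|$ at a point $z$. Then $|R_k[f]|\ge|P_2|$ by (4.9), and the bound $|w_k|\le Ce^{cy}$ gives (5.2) at $z$. By (5.1), this covers the range $\tau\ge2$.

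By (4.8), it follows that $U=O(\log r)$ for $2\le\tau\le4$. The gradient bound in (4.1), integrated vertically, extends this to $1/2\le\tau\le4$ and gives $|\nabla U|\le C$ there. On a vertical segment in this region, $r$ is constant up to a factor $1+o(1)$. For $z,z'$ on such a segment, (4.8) therefore gives
$$\big|\log|f^{(k)}(z)|-\log|f^{(k)}(z')|\big|\le C_1|\tau(z)-\tau(z')|\log r+C.$$
Fix $\delta\in(0,1/10)$ with $(4C_1+1)\delta<1/2$.

Let $1-2\delta\le\tau(z)\le2$, and consider the vertical segment from $z$ up to the level $\tau=3$. There are two cases.

- If $|f^{(k)}|\le r^{n-\delta}$ on the segment, then (4.7), with (5.1) for the rest of the ray, gives $R_k[E](z)=o(r^n)$. So (5.2) holds at $z$.
- Otherwise $|f^{(k)}(z')|>r^{n-\delta}$ at some point $z'$ of the segment. By (5.1), $\tau(z')\le1+2\delta$. Hence $|f^{(k)}(z)|\ge C^{-1}r^{n-\delta-4C_1\delta}\ge r^{n-1/2}$, and (5.2) holds again.

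**Step 2.** Choose a smooth $\theta:\mathbb R\to[0,1]$ with $\theta=0$ on $(-\infty,1-2\delta]$ and $\theta=1$ on $[1-\delta,\infty)$. On $H$ define
$$\tilde R=R_2[f]-\theta(\tau)R_2[P],\qquad\tilde w=\frac{2\tilde R}{d^2f^{(k)}},\qquad\tilde N=y^{-1/2}|\tilde R|.$$
Outside the zone $1-2\delta\le\tau\le1-\delta$, the function $\tilde R$ equals $R_2[f]$ or $R_2[E]$. Since $E^{(k)}=f^{(k)}$, the identities (3.1) and (3.2) hold there for $\tilde R,\tilde w,\tilde N$.

Inside the zone, put $\Xi=\theta(\tau)R_2[P]$. Because $k\ge3$, (4.9) and (5.2) give
$$|\Xi|+y|\nabla \Xi|+y^2|\nabla^2\Xi|=O(r^{n-1})=o(y^2|f^{(k)}|)\qquad(r\to\infty).$$
Consequently
$$\partial\tilde R=-df^{(k)}(1+o(1)),\quad d\,\bar\partial\tilde R=\tilde R+\overline{\tilde R}+o(y^2|f^{(k)}|),\quad\partial\bar\partial\tilde R=-f^{(k)}(1+o(1)).$$
The computation of (3.2) now gives, as $r\to\infty$,
$$y^2\Delta\log|\tilde w|\ge2-\frac2{|\tilde w|}-o(1)\quad\text{where }|\tilde w|\ge1, \tag{5.3}$$
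$$y|\nabla\log\tilde N|\ge\frac{1-o(1)}{|\tilde w|}-\frac12. \tag{5.4}$$
For large $r$ we also have $|\partial\tilde R|>|\bar\partial\tilde R|$ at zeros of $\tilde R$, so these zeros are isolated.

By (5.3), the function $\tilde s=\log^+(|\tilde w|/1.1)$ is subharmonic for large $r$. It vanishes near each real point, since $\tilde w=w$ there. Moreover $\tilde s=O(\log r)$. Indeed, for $\tau\le1-\delta$ we have $|\tilde w|\le|w|+o(1)\le Cr$ by (4.5). For $\tau\ge1-\delta$ we have $|\tilde w|\le Cry^C$ by (5.1) and (5.2).

Lemma 2.1 shows that $\tilde s\to0$ at infinity. So $|\tilde w|\le1.2$ outside a compact subset of $H$. By (5.4), and by (3.2) near $\mathbb R$, Lemma 2.2 applies to $\tilde N$.

The difference $\tilde R-R$ is smooth on $H$ and vanishes near $\mathbb R$. So every pole of $f$ in $H\cup\mathbb R$ is the centre of arbitrarily small peaks of $\tilde N$. Hence $f$ has finitely many poles, a contradiction. ∎

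## 6. Proofs of Theorems 3(b) and 1

Now let $k=2$, and suppose that $f$ has infinitely many poles, all but finitely many of them real and simple. Then $c>0$ and $P=\ell=\ell_1+i\ell_2$, where $\ell_1,\ell_2$ are real and $\ell_2\not\equiv0$.

At a simple pole $x_0$, put $t=z-x_0$. Then $f''=\text{const}\cdot t^{-3}(1+O(t^3))$, and therefore
$$M=\frac{f'''}{f''}=-\frac3t+O(t^2). \tag{6.1}$$
Steps 1 and 2 both rest on the absence of constant and linear terms in (6.1).

### Step 1: $n(r,f)=O(r)$, and $f$ has finite order

Use the notation of Lemma 4.4, with $r$ large. Let $x_1<\dots<x_\nu$ be the poles of $f(r(a+\zeta))$ in $(-1,1)$. Put
$$c_j=\chi(x_j),\qquad\sigma=\sum_jc_j,\qquad u(\zeta)=\sum_j\frac{c_j}{\zeta-x_j}.$$
With $t=\zeta-x_j$ we have $u=c_j/t+a_j+b_jt+O(t^2)$, where
$$a_j=\sum_{m\ne j}\frac{c_m}{x_j-x_m},\qquad b_j=-\sum_{m\ne j}\frac{c_m}{(x_j-x_m)^2}.$$

Since $|u|\le\sigma/|\operatorname{Im}\zeta|$, (4.10) shows that the residues of $r\chi M_ru^2$ in $\Lambda$ have sum $O(r\sigma^2)$. The residues arising from zeros of $f''$ are non-negative. By (6.1), the residue at $x_j$ is
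$$-3c_j(a_j^2+2b_jc_j)-6\chi'(x_j)a_jc_j-\tfrac32\chi''(x_j)c_j^2.$$

The residues $3(c_ja_j^2+b_jc_j^2)$ of the rational function $u^3$ have sum zero, so we may add them. This cancels the terms in $a_j^2$. Also $\chi''$ is bounded on $(-1,1)$, so
$$\sum_j\chi'(x_j)a_jc_j=\sum_{j<m}c_jc_m\frac{\chi'(x_j)-\chi'(x_m)}{x_j-x_m}=O(\sigma^2).$$
We conclude that
$$\sum_{j\ne m}\frac{c_j^2c_m}{(x_j-x_m)^2}=-\sum_jb_jc_j^2\le Cr\sigma^2.$$

Let $\gamma_j=\min(c_j,c_{j+1})$. On $(-1,1)$ the function $\chi$ is unimodal and at most $1$, so $\sum\gamma_j\ge\sigma-1$. By Hölder's inequality, the left side of the last display is at least
$$\sum_j\frac{\gamma_j^3}{(x_{j+1}-x_j)^2}\ge\frac14\Big(\sum_j\gamma_j\Big)^3\ge\frac{(\sigma-1)^3}4.$$
Hence $\sigma=O(r)$. Taking $a=\pm2$, we see that $f$ has $O(r)$ poles with $3r/2\le|z|\le5r/2$. Thus $n(r,f)=O(r)$.

Let $\Pi$ be the Weierstrass product with factors of genus one formed with all the poles of $f$, counted with multiplicity. It is real and has order at most $1$. Theorem B, applied to $f=(f\Pi)/\Pi$, shows that $f$ has finite order.

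### Step 2: a function with non-negative residues

Let $\psi=\Pi'/\Pi$. For $\beta\in\mathbb R$ define
$$\Omega_\beta=\big(M+2(\psi+\beta)\big)(\psi+\beta)^2+\tfrac12\psi''.$$
At a real simple pole of $f$, write $\psi+\beta=1/t+\alpha_0+\alpha_1t+O(t^2)$, with $\alpha_0,\alpha_1$ real. Then (6.1) gives
$$\Omega_\beta=\Big(-\frac1t+2\alpha_0+2\alpha_1t\Big)\Big(\frac1{t^2}+\frac{2\alpha_0}t+\alpha_0^2+2\alpha_1\Big)+\frac1{t^3}+O(1)=\frac{3\alpha_0^2}t+O(1).$$
At a real zero of $f''$, too, $\Omega_\beta$ has at most a simple pole, with non-negative residue.

Let $X$ be the finite set consisting of the non-real zeros of $f''$ and the poles of $f$ that are non-real or multiple. Let $T_\beta$ be the sum of the principal parts of $\Omega_\beta$ at the points of $X$. Then $\Omega_\beta-T_\beta$ is real, and all its poles are real and simple with positive residues. So $(\operatorname{Im}(\Omega_\beta-T_\beta))^+$ is subharmonic on $H$ and tends to $0$ at every real point.

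Since $f''$ and $\Pi$ have finite order, Hadamard factorisation gives $|\Omega_\beta|\le|z|^Cy^{-3}$ for large $z\in H$. In angles we have $M=O(1)$, and Step 1 gives
$$\psi=O(\log|z|),\qquad \psi''=O(|z|^{-2}\log|z|).$$
Thus $\Omega_\beta=o(|z|)$ in angles, and Lemma 2.1 yields
$$\operatorname{Im}\Omega_\beta\le\operatorname{Im}T_\beta\quad\text{on }H,\text{ for every }\beta\in\mathbb R. \tag{6.2}$$

We claim that $\operatorname{Im}T_\beta(iy)\le C/y$ for large $y$, uniformly in $\beta$. If $X$ is empty, then $T_\beta=0$. Otherwise $T_\beta$ is a quadratic polynomial in $\beta$ whose coefficients are $O(1/|z|)$. The coefficient of $\beta^2$ is the sum of the principal parts of $M+6\psi$ on $X$. All these poles are simple with positive integer residues. So this coefficient has imaginary part at most $-1/(2y)$ at $iy$, for large $y$. Hence
$$\operatorname{Im}T_\beta(iy)\le\frac{C+C|\beta|-\beta^2/2}{y},$$
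which proves the claim.

Put $\lambda=-\operatorname{Im}\psi(iy)$ and $\mu=\operatorname{Im}M(iy)$. Apply (6.2) at $iy$ with $\beta=-\operatorname{Re}\psi(iy)$. Then $\psi(iy)+\beta=-i\lambda$, so
$$\lambda^2(2\lambda-\mu)\le\operatorname{Im}T_\beta(iy)+O(y^{-2}\log y).$$
Since $\mu\to c>0$, for large $y$ either $2\lambda\le\mu$ or $\lambda\ge c/4$. In both cases
$$\frac d{dy}\log|\Pi(iy)^2f''(iy)|=2\lambda-\mu\le\begin{cases}C/y&\text{in general},\\ Cy^{-2}\log y&\text{if }X=\emptyset.\end{cases}$$
Therefore, as $y\to+\infty$,
$$\Pi(iy)^2f''(iy)=\begin{cases}O(y^C)&\text{in general},\\ O(1)&\text{if }X=\emptyset.\end{cases} \tag{6.3}$$

### Step 3: proof of Theorem 3(b)

The function
$$D=(f\Pi-\ell\Pi)(f\Pi-\ell^*\Pi)$$
is real, entire, of finite order, and non-negative on $\mathbb R$. Since $M\to ic$, (4.7) gives $f-\ell\sim-f''/c^2$ in angles. Also $f-\ell^*\sim2i\ell_2$ in angles. Hence
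$$D\sim-2ic^{-2}\ell_2\,\Pi^2f''\quad\text{in angles}. \tag{6.4}$$

Let $D_1(z)=D(z)D(-z)$. Since $n(r,f)=O(r)$, the product $\Pi(z)\Pi(-z)$ has exponential type. By (6.4), symmetry and the Phragmén–Lindelöf principle, so does $D_1$. By (6.3), $D_1(iy)=|D(iy)|^2$ is polynomially bounded.

We use Cartwright's theorem [13, Ch. V] in the following form. If an even entire function of exponential type $\kappa$ is polynomially bounded on the imaginary axis, then its zeros in a small sector about the positive imaginary axis have linear density $\kappa/\pi$. By (6.4), $D_1$ has finitely many zeros in such a sector, so its type is zero. A function of zero exponential type that is polynomially bounded on a line is a polynomial. Thus $D_1$ is a polynomial, and $D$ has finitely many zeros.

It follows that $B=(f-\ell)/(f-\ell^*)$ has finitely many zeros and poles. It has finite order, modulus $1$ on $\mathbb R$, and $\log|B|=-cy+o(|z|)$ in angles. Hence $B=\Theta e^{icz}$ with $\Theta$ rational and $|\Theta|=1$ on $\mathbb R$. ∎

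### Step 4: proof of Theorem 1

Let $f$ be as in Theorem 1. By Proposition 4.5(ii) it has infinitely many poles, so Steps 1–3 apply, with $X=\emptyset$.

By (6.3) and (6.4), $D(iy)=O(y)$. So $\deg D_1\le2$, and $D$ has at most one zero, counted with multiplicity. But the non-real zeros of $D$ occur in conjugate pairs, and its real zeros have even multiplicity. Hence $D$ has no zeros.

Thus $f-\ell$ and $f-\ell^*$ have no zeros, and $\Theta$ is constant. So $B=e^{2i(az+b)}$ with $a=c/2$ and $b$ real. Solving for $f$ gives
$$f=\ell_1-\ell_2\cot(az+b).$$
If $\ell_2$ is constant, this is (1.1) after a change of $b$. Otherwise let $x_0$ be the zero of $\ell_2$. It must be a pole of $\cot(az+b)$, since $f(x_0)=\ell(x_0)$ if it is not. Changing $b$ by a multiple of $\pi$ makes $ax_0+b=0$, which gives (1.2).

In case (1.2), put $t=az+b$. Then
$$f'(z)\sin^2t=aA(\sin t\cos t-t)+A_1\sin^2t.$$
The right side is a real entire function of $t$, of order one, with finitely many real zeros. If it had finitely many zeros in all, it would be a polynomial times $e^{\kappa t}$ with $\kappa$ real. That is impossible, because it grows exponentially on the imaginary axis. So $f'$ has infinitely many non-real zeros. ∎

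## 7. Proof of Theorem 4

Put $t=\cot z$. For a real rational function $g$ with $g(\infty)=0$ and all its poles in $\pi\mathbb Z$, let
$$f_g=(t-1)(t-3)+(1+t^2)g.$$
Then
$$f_g'\sin^2z=-2(t-2)+g'-2tg,$$
$$f_g''\sin^2z=2(3t-1)(t-1)+g''-4tg'+(2+6t^2)g.$$
Call $g$ *admissible* if $g\ne-1$ on $\pi\mathbb Z$ and all zeros of $f_g,f_g',f_g''$ are real and simple. The formulas show that $g=0$ is admissible.

Let $g$ be admissible, with a pole of order $m\ge0$ at $\pi j$, where $m=0$ means no pole. Then $f_g$ has a pole of order $m+2$ there. We claim that
$$g_\varepsilon=g+\varepsilon(z-\pi j)^{-m-1}$$
is admissible for all small real $\varepsilon\ne0$. The condition $g_\varepsilon\neq-1$ on $\pi\mathbb Z$ is clear, so we consider the zeros.

With $g_\varepsilon$ in place of $g$, each of the three displayed right sides is a polynomial in $t$. As $z\to\infty$, its coefficients tend, uniformly for $|\varepsilon|\le1$, to those of a polynomial of the same degree with simple real roots. By Rouché's theorem, all large zeros lie in small discs centred at the real points where $\cot z$ equals one of these roots, with exactly one zero in each disc. By symmetry they are real.

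Now take a large fixed disc whose boundary contains no zeros or poles of $f_g,f_g',f_g''$. For small $\varepsilon$, the simple real zeros inside it remain simple and real. Each of the three functions gains exactly one pole in this disc, counted with multiplicity. By the argument principle it gains exactly one zero, which lies near $\pi j$. This zero is real by symmetry. The claim follows.

Starting from $g=0$, apply this operation $m_1-2$ times at $\pi$, then $m_2-2$ times at $2\pi$, and so on. Choose the numbers $\varepsilon$ so small that the resulting series converges locally uniformly to a meromorphic function $g$. Then $f=f_g$ has only real poles, and its pole at $\pi j$ has order $m_j$. By Hurwitz's theorem in each open half-plane, $f,f',f''$ have only real zeros. Since the $m_j$ are arbitrary, $N(r,f)$ can grow arbitrarily fast, and hence so can $T(r,f)$. ∎
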